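\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\inv}{^{-1}}
\newcommand{\ii}{\mathrm i}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\pre}{\preccurlyeq}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Fixed points of automorphisms]{Fixed points of automorphisms of complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F55, 20F36, 32S22, 52C35}
\begin{abstract}
Let $G\subset\GL(V)$ be a finite complex reflection group. We prove that the restriction of its reflection arrangement to any intersection of reflecting hyperplanes is a $K(\pi,1)$ arrangement, which answers a question of Amend, Deligne and R\"ohrle. The same holds, component by component, for the fixed space of any finite group of linear or antilinear maps normalizing $G$. Both statements come from a fixed point theorem: in the universal cover of any stratum of $V$, a finite group of lifts of such maps has a non-empty contractible set of fixed points. As applications we obtain Springer theory in the braid group of an arbitrary reflection coset, and the asphericity of the components of the real locus of $V^\reg/G$.
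\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a finite dimensional complex vector space and let $G\subset\GL(V)$ be a finite group generated by (pseudo-)reflections. A \emph{flat} is an intersection of reflecting hyperplanes of $G$; the space $V$ counts as one. For a real subspace $E$ of $V$, we write $E^\reg$ for what is left of $E$ after removing the reflecting hyperplanes which do not contain it. The sets $Z^\reg$, for $Z$ a flat, form the stratification of $V$ by stabilizers. This paper concerns the topology of these strata, and of the fixed points in them of automorphisms of $G$. Our first result is the following.

\begin{theorem}\label{flats}
For every finite complex reflection group $G$ and every flat $Z$, the space $Z^\reg$ is a $K(\pi,1)$.
\end{theorem}

The case $Z=V$ is due to Deligne \cite{De} for real groups, to Nakamura \cite{Na} for the infinite series, to Orlik and Solomon \cite{OS} for Shephard groups, and to Bessis \cite{Be} for the six remaining groups. It does not formally imply the general case, since a restriction of a $K(\pi,1)$ arrangement need not be a $K(\pi,1)$ arrangement \cite{AMR}. The question for all flats is the subject of the paper \cite{ADR} of Amend, Deligne and R\"ohrle. They settle the infinite series, and show that the known cases, which include all flats of real groups, leave eight arrangements undecided, coming from three exceptional groups.

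Flats are the fixed spaces of subgroups of $G$, and it is natural to allow outer automorphisms as well. Marin and Michel \cite{MM} showed that, for irreducible $G$, the automorphisms preserving the reflections are built from those induced by $N_{\GL(V)}(G)$, that is, inner and diagram automorphisms, and from Galois automorphisms. The Galois automorphisms attached to complex conjugation, which always exist by \cite[Theorem 1.3]{MM}, are those induced by antilinear maps. We therefore introduce the group $N^\pm$ of all linear or antilinear bijections of $V$ which normalize $G$.

\begin{theorem}\label{fixed}
Let $A$ be a finite subgroup of $N^\pm$ and let $E=V^A$. Every connected component of $E^\reg$ is a $K(\pi,1)$.
\end{theorem}

This applies to all eigenspaces, maximal or not, of the elements of finite order of $N_{\GL(V)}(G)$. When $A$ contains antilinear maps, $E^\reg$ is the complement of a union of real subspaces of codimensions $1$ and $2$.

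Both theorems are consequences of a fixed point property, which is our main result. We denote by $\wt Z$ the universal cover of $Z^\reg$.

\begin{theorem}\label{main}
Let $Z$ be a flat and let $A$ be a finite subgroup of $N^\pm$ stabilizing $Z$. Let $\wt A$ be the group of all homeomorphisms of $\wt Z$ which cover an element of $A$. Then the fixed point set of any finite subgroup of $\wt A$ is non-empty and contractible.
\end{theorem}

We give two applications to the braid group $B=\pi_1(V^\reg/G)$, which we let act on $\wt V$. Let $\bpi\in B$ be the full twist, the class of the loop $t\mapsto e^{2\ii\pi t}v$. For $\phi\in N_{\GL(V)}(G)$ of finite order, let $B\phi$ be the set of homeomorphisms of $\wt V$ covering the action of $\phi$ on $V^\reg/G$. Given $\theta\in\BQ$, we call $\beta\in B\phi$ \emph{periodic of slope} $\theta$ if $\beta^d=\bpi^{d\theta}$ for some integer $d>0$ with $d\theta\in\BZ$.

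\begin{corollary}\label{periodic}
Let $\zeta=e^{2\ii\pi\theta}$. The coset $B\phi$ contains periodic elements of slope $\theta$ if and only if some $w\phi\in G\phi$ has a $\zeta$-eigenvector in $V^\reg$. These elements then form a single class under conjugation by $B$. The centralizer in $B$ of any of them is isomorphic to the braid group of $C_G(w\phi)$, a reflection group on the $\zeta$-eigenspace of $w\phi$.
\end{corollary}

For $\phi=1$ this is due to Bessis \cite{Be} when $G$ is well-generated and to Garnier \cite{Ga} in general. The twisted problem goes back to the work of Brou\'e and Michel \cite{BM} on Deligne--Lusztig varieties. Proposition \ref{relative} extends the corollary to all strata, which is the setting suggested by parabolic Deligne--Lusztig varieties \cite{DM}.

For irreducible $G$, Marin and Michel construct a $\BQ$-form of $V$ for which $G$ is Galois stable, so that $X=V^\reg/G$ is defined over $\BQ$ \cite[Corollary 1.9]{MM}.

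\begin{corollary}\label{real}
The components of $X(\BR)$ are in bijection with the $B$-conjugacy classes of involutions of $\wt V$ covering complex conjugation. Each component is a $K(\pi,1)$, and its fundamental group is the centralizer in $B$ of a corresponding involution.
\end{corollary}

Here the bijection could also be derived from \cite{Be} by Smith theory; the new point is asphericity.

The proof of theorem \ref{main} rests on the Lyashko--Looijenga map and its trivialization, due to Bessis. This map attaches to a point of $Z^\reg$ a configuration of $\dim Z$ non-zero complex numbers. Pushing them to the unit circle retracts $Z^\reg$ onto a compact space, and we show that the natural metric on that space is locally injective. Theorems of Miesch and Lang then apply. Moving the configuration around a circle is the idea behind the circular tunnels of \cite{Be}, and for the open stratum of the symmetric group the retraction is studied by Dougherty and McCammond \cite{DMc}. The passage from lattices to injective metrics is due to Haettel \cite{Ha}, after Huang and Osajda \cite{HO}.

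Two limits of the method should be stated. It is not free of the classification, which enters the results quoted from \cite{Be} and the reduction in section \ref{other}. It also says nothing about the Galois automorphisms which are not induced by $N^\pm$.

\section{Background on the well-generated groups}\label{background}

In this section $G$ is irreducible of rank $n\ge3$, and \emph{well-generated}, which means generated by $n$ reflections.

\subsection{The Lyashko--Looijenga map}
A \emph{configuration} is a finite multiset of complex numbers. Its \emph{type} is the partition formed by its multiplicities. It is \emph{separated} if no two distinct points have the same real part. For configurations $\xi,\xi'$ of the same size, $\delta(\xi,\xi')$ denotes the least $s$ such that their points can be paired at distances at most $s$.

Let $f_1,\ldots,f_n$ be fundamental invariants, in increasing order of degree, and let $h=\deg f_n$. The other degrees are smaller than $h$. We identify $V/G$ with $Y\times\BC$, where $Y$ has coordinates $f_1,\ldots,f_{n-1}$. The reduced equation $\Delta$ of the image of the reflecting hyperplanes can be taken monic of degree $n$ in $f_n$ \cite[Theorem 2.4]{Be}. For $x=(y,z)\in V/G$ we set
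$$\lambda(x)=\text{the configuration of the roots of }T\mapsto\Delta(y,z+T).$$
We also regard $\lambda$ as a function on $V$. By homogeneity $\lambda(\zeta v)=\zeta^h\lambda(v)$ for $\zeta\in\BC^\times$. In particular we can make $\lambda(v)$ separated by multiplying $v$ by a scalar of modulus $1$.

\subsection{Labels}
Let $\ell$ be the length function on $G$ with respect to the set of all reflections, and write $u\pre w$ when $\ell(u)+\ell(u\inv w)=\ell(w)$. A \emph{factorization} of $w$ is a sequence $(w_1,\ldots,w_j)$ of non-trivial elements with product $w$ and $\sum\ell(w_i)=\ell(w)$. Taking partial products identifies factorizations of $w$ with chains from $1$ to $w$ for $\pre$. Since $\ell$ is invariant under conjugation, each $w_i$ satisfies $w_i\pre w$. A factorization is \emph{adapted} to a separated configuration if the lengths of its entries are the multiplicities of the points, read from left to right.

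Bessis singles out a Coxeter element $c$, of length $n$, and attaches to each $x\in V/G$ a factorization of $c$, its \emph{label}. We need it only when $\lambda(x)$ is separated.

\begin{theorem}[Bessis]\label{bessis}
\leavevmode
\begin{enumerate}
\item The map $\lambda$, from $V/G$ to the configurations of size $n$, is proper with finite fibers.
\item The multiplicity of $0$ in $\lambda(v)$ is the codimension of the smallest flat containing $v$.
\item If $\xi$ is separated, the label is a bijection from $\lambda\inv(\xi)\subset V/G$ onto the set of factorizations of $c$ adapted to $\xi$.
\item Let $\lambda(x)$ be separated, with distinct points $z_1,\ldots,z_j$, and let $(w_1,\ldots,w_j)$ be the label of $x$. If $x'$ is close enough to $x$ and $\lambda(x')$ is separated, then the label of $x'$ \emph{refines} that of $x$: each $w_i$ is the product, from left to right, of the entries attached to the points of $\lambda(x')$ near $z_i$.
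\item The interval $[1,c]$ is a lattice for $\pre$.
\end{enumerate}
\end{theorem}

Assertions (1) and (2) are in \cite[\S5]{Be}. Assertion (4) is the Hurwitz rule of \cite[\S\S6--7]{Be}, assertion (3) is the trivialization theorem \cite[Theorem 7.20]{Be}, and (5) is \cite[Lemma 8.6]{Be}.

Bessis assumes that all reflections have order $2$. The other groups considered in this section are $G(d,1,n)$ for $d\ge3$, $G_{25}$, $G_{26}$ and $G_{32}$. For suitable invariants they have the same $\Delta$ as the Coxeter groups of types $B_n$, $A_3$, $B_3$ and $A_4$ respectively \cite{OS}, hence the same map $\lambda$. For them we take $c$, $\ell$ and the labels in the Coxeter group. Assertion (2) remains true because the strata can be read on $\Delta$: their tangent spaces are spanned by the vector fields tangent to the hypersurface $\Delta=0$ \cite[Corollary 6.114]{OT}.

\subsection{Restriction to a flat}\label{restriction}
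Fix a flat $Z$ of dimension $m>0$ and codimension $k$. For a configuration $\eta$ of $m$ points of $\BC^\times$, let $\eta^+$ be obtained by adding $0$ with multiplicity $k$. By \ref{bessis}(2), we may define a map $\nu$ on $Z^\reg$ by
$$\lambda(v)=\nu(v)^+.$$

Let $X_k\subset V/G$ be the set where $0$ has multiplicity exactly $k$ in $\lambda$. Its preimage in $V$ is the topological disjoint union of the strata of codimension $k$. By Steinberg's theorem \cite{St}, an element of $G$ fixing a point of $Z^\reg$ fixes $Z$ pointwise. Hence $Z^\reg$ is a finite covering of a connected component of $X_k$. It follows from \ref{bessis}(1) that $\nu$ is a proper map with finite fibers to the space of configurations of $m$ points of $\BC^\times$.

\begin{lemma}\label{local}
Let $v\in Z^\reg$ with $\lambda(v)$ separated. Let $z_1,\ldots,z_j$ be the distinct points of $\nu(v)$, and $w_1,\ldots,w_j$ the corresponding entries of the label. Let $\Omega$ be the closed ball of radius $\eps$ about $\nu(v)$.

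If $\eps$ is small enough, $v$ has a neighborhood $U$, open and closed in $\nu\inv(\Omega)$, with the following property. For every $\eta\in\Omega$ with $\eta^+$ separated, the label identifies $U\cap\nu\inv(\eta)$ with the set of $j$-tuples whose $i$-th term is a factorization of $w_i$ adapted to the part of $\eta$ near $z_i$.
\end{lemma}
\begin{proof}
Let $x$ be the image of $v$ in $V/G$. Choose disjoint open neighborhoods $O(x'')$ of the finitely many points $x''$ with $\lambda(x'')=\lambda(x)$, on which \ref{bessis}(4) holds. Take $O(x)$ so small that $O(x)\cap X_k$ is evenly covered by $Z^\reg$, and let $O$ be the sheet containing $v$. By properness, for small $\eps$ the sets $O(x'')$ cover the preimage of the closed $\eps$-ball about $\lambda(x)$. Thus $U=O\cap\nu\inv(\Omega)$ is open and closed in $\nu\inv(\Omega)$.

By \ref{bessis}(3) the points $x''$ have distinct labels. So a point above a separated $\eta^+$ lies in $O(x)$ if and only if its label refines that of $x$. We conclude by applying \ref{bessis}(3) to $\eta^+$, noting that the entry attached to $0$, if there is one, is not subdivided.
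\end{proof}

\begin{lemma}\label{covering}
Above the set of configurations of a given type, $\nu$ is a covering map.
\end{lemma}
\begin{proof}
We work near a configuration $\eta$, and may rotate it so that $\eta^+$ is separated. Apply \ref{local} to each point of $\nu\inv(\eta)$. For small $\eps$ the resulting sets $U$ are disjoint and cover $\nu\inv(\Omega)$. A configuration $\eta'\in\Omega$ of the same type as $\eta$ has exactly one point near each point of $\eta$. Thus $\eta'^+$ is separated, and each $U$ has exactly one point above $\eta'$. Above the given type, $\nu$ restricted to $U$ is therefore a proper continuous bijection, hence a homeomorphism.
\end{proof}

\section{The group $N^\pm$}

\subsection{The action on configurations}

\begin{lemma}\label{equivariance}
Let $G$ be as in section \ref{background} and let $a\in N^\pm$ have finite order. There is a map $\hat a:\BC\to\BC$ of the form $z\mapsto\chi z$ or $z\mapsto\chi\bar z$, with $|\chi|=1$, such that $\lambda(av)=\hat a(\lambda(v))$ for all $v\in V$.
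\end{lemma}
\begin{proof}
Set $a^*f=f\circ a$ if $a$ is linear and $a^*f=\overline{f\circ a}$ otherwise. This is a graded ring automorphism of $\BC[V]^G$. It preserves $\BC[f_1,\ldots,f_{n-1}]$, which is generated by the invariants of degree less than $h$. Modulo this subalgebra, $a^*f_n$ is a non-zero multiple of $f_n$. Hence $a$ acts on $Y\times\BC$ by
$$(y,z)\mapsto(ay,\ \hat a(z)+b(y))$$
for some function $b$, where $\hat a(z)$ is $\chi z$ or $\chi\bar z$.

Since $a$ permutes the reflecting hyperplanes, $a^*\Delta$ is a scalar multiple of $\Delta$. So $z\mapsto\hat a(z)+b(y)$ carries the roots of $\Delta(y,\cdot)$ to those of $\Delta(ay,\cdot)$, with their multiplicities. This gives the formula. Finally $a\mapsto\hat a$ is a homomorphism, so $\hat a$ has finite order and $|\chi|=1$.
\end{proof}

\subsection{Equivariant asphericity}
Let a finite group $A$ act smoothly on a connected manifold $M$. Let $\wt M$ be the universal cover, $\Pi$ its group of deck transformations, and $\wt A$ the group of homeomorphisms of $\wt M$ covering elements of $A$. Then $\wt A/\Pi$ is the image of $A$ in the homeomorphisms of $M$.

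We say that $M$ is \emph{$A$-aspherical} if $\wt M^F$ is non-empty and contractible for each finite subgroup $F\subset\wt A$. Theorem \ref{main} asserts that $Z^\reg$ is $A$-aspherical. The property depends only on the image of $A$. It implies that $\Pi$ is torsion-free, since $\Pi$ acts freely.

\begin{lemma}\label{formal}
Let $M$ be $A$-aspherical and let $A_0\subset A$ be a subgroup. Call \emph{lift} of $A_0$ a subgroup of $\wt A$ mapping isomorphically onto the image of $A_0$ in $\wt A/\Pi$.
\begin{enumerate}
\item The components of $M^{A_0}$ are in bijection with the $\Pi$-conjugacy classes of lifts of $A_0$. The component attached to a lift $F_0$ has universal cover $\wt M^{F_0}$ and fundamental group $C_\Pi(F_0)$. In particular it is a $K(\pi,1)$.
\item A component of $M^{A_0}$ which is stable under $A$ is $A$-aspherical.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p\in\wt M$ lie above $M^{A_0}$. Each element of $A_0$ is covered by a unique homeomorphism fixing $p$. These homeomorphisms form a lift of $A_0$, which depends on $p$ in a locally constant way. Conversely, for any lift $F_0$ the set $\wt M^{F_0}$ is non-empty and contractible. Hence the sets $\wt M^{F_0}$ are exactly the components of the preimage of $M^{A_0}$.

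An element $\gamma\in\Pi$ sends $\wt M^{F_0}$ to the component attached to $\gamma F_0\gamma\inv$. If $\gamma$ normalizes $F_0$ it centralizes it, because $[\gamma,F_0]\subset\Pi\cap F_0=1$. This proves (1).

Let $M_0$ be a component stable under $A$, with universal cover $\wt M_0=\wt M^{F_0}$, and let $S$ be the stabilizer of $\wt M_0$ in $\wt A$. A homeomorphism of $\wt M_0$ covering $a\in A$ is the restriction of an element of $S$, namely the one covering $a$ which agrees with it at one point. The kernel of the restriction map on $S$ contains $F_0$, and it is finite since it fixes a point. So if $F$ is a finite group of such homeomorphisms of $\wt M_0$, its preimage $F'\subset S$ is finite and contains $F_0$. Thus $\wt M_0^F=\wt M^{F'}$, which proves (2).
\end{proof}

\section{Injective metric spaces}

\subsection{From local to global}
A metric space is \emph{injective} if every family of closed balls $B(x_\alpha,r_\alpha)$ such that $d(x_\alpha,x_\beta)\le r_\alpha+r_\beta$ for all $\alpha,\beta$ has a common point. Injective spaces are geodesic and contractible. Their closed balls are injective, and so are their finite products with the supremum metric. The \emph{combinatorial dimension} of a metric space is the supremum of the dimensions of the injective hulls of its finite subsets, which are polyhedra. For these notions see \cite{La}. We use the two following theorems.

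\begin{itemize}
\item (Miesch \cite[Theorem 1.2]{Mi}.) A complete, locally compact, simply connected, locally injective length space of locally finite combinatorial dimension is injective.
\item (Lang \cite[Proposition 1.2]{La}.) If a group of isometries of an injective space has bounded orbits, its fixed point set is non-empty and injective, hence contractible.
\end{itemize}

\begin{proposition}\label{localglobal}
Let $C$ be a compact connected length space of finite topological dimension, in which every point is the center of an injective closed ball of positive radius. Then any finite group of isometries of the universal cover $\wt C$ has a non-empty contractible fixed point set.
\end{proposition}
\begin{proof}
With the lifted length metric, $\wt C$ is complete, locally compact and locally isometric to $C$. The injective hull of a finite subset of an injective ball embeds isometrically in that ball, so its dimension is at most $\dim C$. Thus $\wt C$ is injective by Miesch's theorem, and Lang's theorem applies.
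\end{proof}

\subsection{The local model}
We return to the notation of section \ref{background}. Let $1\ne w\pre c$. By \ref{bessis}(5), the interval $[1,w]$ is a finite lattice. Let $K(w)$ be the set of non-decreasing, right-continuous step functions $f:\BR\to[1,w]$ which are equal to $1$ near $-\infty$ and to $w$ near $+\infty$. This is a variant of the affine version of a lattice considered in \cite{Ha}.

Giving $f$ amounts to giving a configuration $J(f)$ of $\ell(w)$ real numbers, with distinct points $t_1<\cdots<t_p$, and a factorization $(u_1,\ldots,u_p)$ of $w$ adapted to it. The correspondence is $f(t)=\prod_{t_i\le t}u_i$.

We define $d(f,g)$ as the least $s\ge0$ such that
$$f(t)\pre g(t+s)\quad\text{and}\quad g(t)\pre f(t+s)\qquad\text{for all }t\in\BR.$$
The minimum exists by right-continuity, and $d$ is clearly a metric. For instance, if $[1,w]$ has rank $2$ and three atoms, $K(w)$ consists of three half-planes $\{t_1\le t_2\}$, each with the supremum metric, glued along the diagonal.

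\begin{lemma}\label{injective}
The space $K(w)$ is injective.
\end{lemma}
\begin{proof}
Consider a non-empty family with $d(f_\alpha,f_\beta)\le r_\alpha+r_\beta$, and put
$$g(t)=\bigwedge_\alpha f_\alpha(t+r_\alpha).$$
This function is non-decreasing. As the lattice is finite, the meet defining $g(t)$ is already the meet of finitely many of its terms. These terms do not change when $t$ increases slightly, so $g$ is right-continuous.

For every $\beta$ we have $g(t)\pre f_\beta(t+r_\beta)$ by definition. We also have $f_\beta(t)\pre f_\alpha(t+r_\alpha+r_\beta)$ for all $\alpha$, whence $f_\beta(t)\pre g(t+r_\beta)$. These two inequalities show that $g\in K(w)$ and that $d(g,f_\beta)\le r_\beta$.
\end{proof}

\begin{lemma}\label{balls}
Let $f\in K(w)$, and let $s\ge0$ be less than half of every gap between distinct points of $J(f)$. Then $d(f,g)\le s$ if and only if $\delta(J(f),J(g))\le s$ and the factorization of $g$ refines that of $f$.

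In particular, $d(f,g)=\delta(J(f),J(g))$ for all $g$ in a neighborhood of $f$.
\end{lemma}
\begin{proof}
Let $t_1,\ldots,t_p$ be the distinct points of $J(f)$. The inequality $d(f,g)\le s$ means that $f(t-s)\pre g(t)\pre f(t+s)$ for all $t$. This forces $g=f$ outside the disjoint intervals $[t_i-s,t_i+s)$. Conversely, if $g=f$ outside these intervals, the inequalities hold inside them because $g$ is non-decreasing. Now $g=f$ outside these intervals exactly when all the jumps of $g$ lie in the intervals $[t_i-s,t_i+s]$, and those in the $i$-th one have product $u_i$. This is the stated condition.

For the last assertion, apply the equivalence first with $s=d(f,g)$ and then with $s=\delta(J(f),J(g))$.
\end{proof}

Given $w_1,\ldots,w_j$, let $K=K(w_1)\times\cdots\times K(w_j)$ with the supremum metric. We extend $J$ to $K$ componentwise, and $\delta$ by taking the maximum over the components.

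\begin{lemma}\label{lengths}
The space $K$ is injective, and any continuous path $\gamma$ in $K$ has the same length as $J\circ\gamma$.
\end{lemma}
\begin{proof}
The first assertion follows from \ref{injective}. By \ref{balls}, each parameter $\tau$ has a neighborhood on which
$$d(\gamma(\tau),\gamma(\tau'))=\delta(J\gamma(\tau),J\gamma(\tau')).$$
By compactness, every subdivision of the parameter interval has a refinement in which this equality holds for any two consecutive points. Refining can only increase the sums which define the two lengths, so their suprema agree.
\end{proof}

\section{Theorem \ref{main} for the well-generated groups}\label{wellgen}

Let $G$ be as in section \ref{background}, and let $Z$ and $A$ be as in theorem \ref{main}. We may assume $Z\ne0$. We set
$$C=\{v\in Z^\reg\mid\text{all points of }\nu(v)\text{ lie on the unit circle}\}.$$
This set is compact since $\nu$ is proper, and it is stable under $A$ by \ref{equivariance}.

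\subsection{The retraction}

\begin{proposition}\label{retraction}
There is a strong deformation retraction of $Z^\reg$ onto $C$ which commutes with $A$.
\end{proposition}
\begin{proof}
We first record a property of $\nu$. Let $L$ be a compact set of configurations in $\BC^\times$ and let $\eps>0$.
\begin{quote}
$(*)$ There is $\eps'>0$ such that every connected subset of $\nu\inv(L)$ whose image has diameter less than $\eps'$ has itself diameter less than $\eps$.
\end{quote}
Indeed, otherwise there are connected sets $Q_i$ of diameter at least $\eps$ whose images shrink to a point $\eta\in L$. Cover the finite set $\nu\inv(\eta)$ by disjoint open sets of diameter less than $\eps$. By properness their union contains $Q_i$ for large $i$, which is absurd.

For $0\le t\le1$ let $r_t(z)=z/|z|^t$, and let $r_t$ act on configurations in $\BC^\times$. Fix $v\in Z^\reg$. For $t<1$ the map $r_t$ is a bijection, so the type of $r_t(\nu(v))$ is constant. By \ref{covering}, the path $t\mapsto r_t(\nu(v))$ has a unique lift $t\mapsto R_t(v)$ on $[0,1)$ starting at $v$. This lift stays in a compact set, and by $(*)$ it satisfies the Cauchy criterion as $t\to1$. So it extends uniquely to $[0,1]$, and $R_1(v)\in C$.

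To see that $R$ is continuous, let $v_i\to v$. The paths $t\mapsto r_t(\nu(v_i))$ converge uniformly, so they lie in a compact set and are equicontinuous. By $(*)$ their lifts are equicontinuous too. By Ascoli's theorem, any subsequence of the lifts has a uniformly convergent subsequence. Its limit is a lift of $t\mapsto r_t(\nu(v))$ starting at $v$, hence is $t\mapsto R_t(v)$. Thus the lifts converge uniformly to that path, and $R$ is continuous.

Uniqueness of lifts shows that $R_t$ is the identity on $C$. It also shows that $R_t$ commutes with each $a\in A$, since $\hat a$ commutes with $r_t$.
\end{proof}

\subsection{The metric}
From now on $\delta$ is computed, for configurations on the unit circle, with arc length. We define the length of a continuous path $\gamma$ in $C$ to be the length of $\nu\circ\gamma$. We let $d_C(v,v')$ be the infimum of the lengths of the paths from $v$ to $v'$. By \ref{equivariance}, lengths are preserved by $A$. They are also preserved by the scalars of modulus $1$.

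\begin{proposition}\label{charts}
The function $d_C$ is a length metric which induces the topology of $C$. Every point of $C$ is the center of an injective closed ball of positive radius.
\end{proposition}
\begin{proof}
Let $v\in C$. After multiplying by a scalar of modulus $1$, we may assume that $\lambda(v)$ is separated and contains neither $1$ nor $-1$. Let $z_i$ and $w_i$, for $1\le i\le j$, be as in \ref{local}. On a small arc of the circle about $z_i$ the real part is strictly monotone. We parametrize this arc by signed arc length from $z_i$, in the direction of increasing real part.

Take $\eps>0$ so small that \ref{local} holds, that the $z_i$ are more than $4\eps$ apart, and that $\eta^+$ is separated for every configuration $\eta$ on the circle with $\delta(\eta,\nu(v))\le\eps$. For $0<s\le\eps$ put
$$C_s=\{v'\in C\cap U\mid\delta(\nu(v'),\nu(v))\le s\}.$$
This is a compact neighborhood of $v$ in $C$, open and closed in the set of $v'\in C$ satisfying the same inequality.

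Let $K=\prod_iK(w_i)$, and let $f^0\in K$ be the point all of whose components jump only at $0$. By \ref{balls}, the closed ball $K_s$ of radius $s$ about $f^0$ consists of the points all of whose jumps lie in $[-s,s]$. So \ref{local} says precisely that the positions of the points on the arcs, together with the label, define a bijection
$$\psi:C_\eps\longrightarrow K_\eps,$$
which maps $C_s$ onto $K_s$. This bijection is continuous by \ref{bessis}(4) and \ref{balls}, hence is a homeomorphism. As the $z_i$ are more than $4\eps$ apart, optimal pairings respect the arcs, and
$$\delta(\nu(v'),\nu(v''))=\delta(J\psi(v'),J\psi(v''))\qquad\text{for }v',v''\in C_\eps.$$
By \ref{lengths}, $\psi$ therefore preserves the lengths of paths.

Let $v',v''\in C_{\eps/3}$. Their images in $K$ are at distance at most $2\eps/3$. This distance is the least length of a path joining them in $K_\eps$, since $K_\eps$ is injective, hence geodesic. A path from $v'$ to $v''$ which leaves $C_\eps$ must reach a point whose image under $\nu$ is at distance $\eps$ from $\nu(v)$. Its length is then at least $4\eps/3$. Hence $\psi$ is an isometry from $(C_{\eps/3},d_C)$ onto the injective space $K_{\eps/3}$. In the same way, a point outside $C_{\eps/3}$ is at distance more than $\eps/3$ from $v$. So $C_{\eps/3}$ is the closed ball of radius $\eps/3$ about $v$.

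It follows that $d_C$ separates points and induces the topology of $C$. It takes finite values because $C$ is connected, by \ref{retraction}. It is a length metric by construction.
\end{proof}

\subsection{End of the proof}
The compact space $C$ maps with finite fibers, by $\nu$, to the space of configurations of $m$ points on the circle, which has dimension $m$. Thus $\dim C\le m$, and \ref{localglobal} applies to $C$.

The retraction of \ref{retraction} lifts to a strong deformation retraction of $\wt Z$ onto the preimage $\wt C$ of $C$. So $\wt C$ is the universal cover of $C$. By uniqueness of lifts, the lifted retraction commutes with $\wt A$. Moreover $\wt A$ preserves lengths of paths in $\wt C$, so it acts on $\wt C$ by isometries.

Let $F\subset\wt A$ be finite. Then $\wt Z^F$ deformation retracts onto $\wt C^F$, which is non-empty and contractible by \ref{localglobal}. This proves theorem \ref{main} for the irreducible well-generated groups of rank at least $3$.

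\section{Theorem \ref{main} for the other groups}\label{other}

By the Shephard--Todd classification, the irreducible groups not yet treated are those in the following table.
$$
\begin{array}{|l|l|}
\hline
\text{Group}&\text{Reduction}\\
\hline
\text{rank at most }2&\text{a metric of non-positive curvature}\\
G(de,e,n)\text{ with }d,e\ge2,\ n\ge3&\text{the hyperplanes of }G(de,1,n)\\
G_{31}&\text{an eigenspace in }G_{37}=W(E_8)\\
\hline
\end{array}
$$

\subsection{Rank at most $2$}
We may assume $Z\ne0$. It is enough to find a complete $A$-invariant Riemannian metric of non-positive curvature on $Z^\reg$. Indeed, by Cartan's theorem, a finite group of isometries of $\wt Z$ then has a non-empty convex fixed point set.

If $Z$ is a line, $Z^\reg\simeq\BC^\times$ and we take $|dz/z|$. Otherwise $Z=V$ is a plane with at least three reflecting lines. Let $Q$ be a product of linear forms defining them, and let $\Sigma$ be the image of $V^\reg$ in the projective line. The map $v\mapsto([v],Q(v))$ is a finite covering $V^\reg\to\Sigma\times\BC^\times$. We pull back the product of the Poincar\'e metric and of $|dz/z|$. An element of $A$ acts on $\Sigma$ holomorphically or antiholomorphically, and it sends $Q$ to a multiple of $Q$ or of $\overline Q$. So it preserves this metric.

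\subsection{The groups $G(de,e,n)$}
Let $d,e\ge2$ and $n\ge3$. The group $G$ has the same reflecting hyperplanes as the well-generated group $G(de,1,n)$. They form two $G$-orbits: the $n$ coordinate hyperplanes, and $de\binom n2>n$ others. Hence $A$ permutes the coordinate hyperplanes. It therefore normalizes the group of diagonal matrices whose entries are $de$-th roots of unity. Together with $G$, this group generates $G(de,1,n)$. So $A$ normalizes $G(de,1,n)$, and section \ref{wellgen} applies.

\subsection{The group $G_{31}$}
Let $G'=W(E_8)$ act on $V'=\BC^8$, and let $w\in G'$ have a regular eigenvector for the eigenvalue $\ii$. By Springer theory, $G=C_{G'}(w)$ acts faithfully on $V=\ker(w-\ii)$ as the reflection group $G_{31}$. Its reflecting hyperplanes are the traces on $V$ of those of $G'$; see \cite[Theorem 1.9 and Example 1.10]{Be}.

We first extend $A$ to $V'$. Let $\kappa$ be the complex conjugation of $V'$, which commutes with $G'$. Applying $\kappa$, we see that $w\inv$ also has a regular eigenvector for $\ii$. By \cite{Sp} there is thus $u\in G'$ with $uw\inv u\inv=w$. The antilinear map $\tau=u\kappa$ stabilizes $V$, normalizes $G$ and $G'$, and satisfies $\tau^2=u^2\in G$. So
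$$\mathcal N=\BC^\times G\ \cup\ \BC^\times G\tau$$
is a group of transformations of $V'$ which normalizes $G'$ and stabilizes $V$.

The group $G_{31}$ has no diagram automorphism \cite[\S3]{MM}, that is, $N_{\GL(V)}(G)=\BC^\times G$. Hence restriction to $V$ maps $\mathcal N$ onto $N^\pm$. The kernel is finite and contains the group $A_0$ generated by $\ii\inv w$, whose fixed space is $V$. The preimage $A'$ of $A$ in $\mathcal N$ is therefore a finite group containing $A_0$.

Let $Z'$ be the smallest flat of $G'$ containing $Z$. It is stable under $A'$. A reflecting hyperplane of $G'$ contains $Z'$ if and only if it contains $Z$. Since the traces of these hyperplanes are the reflecting hyperplanes of $G$, we get $Z'\cap V=Z$ and
$$Z^\reg=(Z'^{\,\reg})^{A_0}.$$
By section \ref{wellgen}, $Z'^{\,\reg}$ is $A'$-aspherical. By \ref{formal}(2), so is $Z^\reg$, which is what we had to prove.

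\subsection{Non-irreducible groups}
Write $V=V^G\oplus V_1\oplus\cdots\oplus V_p$ and $G=G_1\times\cdots\times G_p$, with $G_i$ irreducible on $V_i$. Then $Z^\reg=V^G\times\prod_iZ_i^\reg$ for some flats $Z_i\subset V_i$, and $\wt Z=V^G\times\prod_i\wt Z_i$. The group $A$ permutes the reflections, so it stabilizes $V^G$ and permutes the $V_i$. Its lifts respect the product decomposition of $\wt Z$ up to the same permutation.

Let $F\subset\wt A$ be finite, and let $F_i$ be the stabilizer in $F$ of the index $i$. Then $\wt Z^F$ is homeomorphic to the product of a real subspace of $V^G$ and of the sets $\wt Z_i^{F_i}$, where $i$ runs over representatives of the $F$-orbits. These sets are non-empty and contractible by the irreducible case. Theorem \ref{main} is now proved for all $G$.

\subsection*{Proof of theorems \ref{flats} and \ref{fixed}}
Theorem \ref{flats} is the case of the trivial group in theorem \ref{main}.

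For theorem \ref{fixed}, let $Z$ be the smallest flat containing $E=V^A$. It is stable under $A$, and a reflecting hyperplane contains $E$ if and only if it contains $Z$. Thus $E^\reg=(Z^\reg)^A$, and we apply \ref{formal}(1).\qed

\section{Periodic elements and real points}

For a flat $Z$, let $N_G(Z)$ be its setwise stabilizer in $G$, and put
$$X_Z=Z^\reg/N_G(Z),\qquad B_Z=\pi_1(X_Z).$$
By Steinberg's theorem $Z^\reg\to X_Z$ is a covering, so $X_Z$ is a manifold with universal cover $\wt Z$.

Let $a\in N^\pm$ have finite order and stabilize $Z$. It normalizes $N_G(Z)$, and the two generate a finite group $A$. The homeomorphisms of $\wt Z$ covering powers of $a$ on $X_Z$ are the elements of $\wt A$. By theorem \ref{main}, $X_Z$ is $\langle a\rangle$-aspherical. In particular $B_Z$ is torsion-free. So a homeomorphism of finite order covering $a$ generates a lift of $\langle a\rangle$, and \ref{formal}(1) takes the following form.

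\begin{lemma}\label{cyclic}
The components of $X_Z^a$ are in bijection with the $B_Z$-conjugacy classes of homeomorphisms of finite order of $\wt Z$ which cover $a$. Each component is a $K(\pi,1)$, whose fundamental group is the centralizer in $B_Z$ of a corresponding homeomorphism.
\end{lemma}

\subsection{Periodic elements}
Let $\phi\in N_{\GL(V)}(G)$ have finite order and stabilize $Z$. We define $\bpi\in B_Z$, the coset $B_Z\phi$ and its periodic elements as we did in the introduction for $Z=V$.

\begin{proposition}\label{relative}
Let $\theta\in\BQ$ and $\zeta=e^{2\ii\pi\theta}$. The $B_Z$-conjugacy classes of periodic elements of slope $\theta$ in $B_Z\phi$ are in bijection with the components of the fixed point set of $\zeta\inv\phi$ on $X_Z$. The centralizer in $B_Z$ of such an element is the fundamental group of the corresponding component.
\end{proposition}
\begin{proof}
Let $(\rho_t)_{t\in\BR}$ be the flow on $\wt Z$ which lifts multiplication by $e^{2\ii\pi t}$. We have $\rho_1=\bpi$, and by uniqueness of lifts $\rho_t$ commutes with every lift of a linear map. So $\beta\mapsto\rho_{-\theta}\beta$ is a bijection, compatible with conjugation by $B_Z$, from $B_Z\phi$ to the set of homeomorphisms covering $\zeta\inv\phi$. The element $\rho_{-\theta}\beta$ has finite order if and only if $\beta$ is periodic of slope $\theta$. We conclude by \ref{cyclic}.
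\end{proof}

\begin{proof}[Proof of corollary \ref{periodic}]
Take $Z=V$. The fixed points of $\zeta\inv\phi$ on $V^\reg/G$ are the images of the regular $\zeta$-eigenvectors of the elements of $G\phi$. This gives the first assertion.

Suppose that $w\phi$ has such an eigenvector, and let $E=\ker(w\phi-\zeta)$. All the elements of $G\phi$ with this property are conjugate under $G$ \cite[\S6]{Sp}, so the fixed point set is the image of $E^\reg$. If $g\in G$ sends a point of $E^\reg$ to a point $v\in E^\reg$, then $w\phi$ and $gw\phi g\inv$ lie in the same coset and agree on the regular vector $v$. They are thus equal. Hence the fixed point set is $E^\reg/C_G(w\phi)$, which is connected.

Finally, $C_G(w\phi)$ is a reflection group on $E$ whose reflecting hyperplanes are the traces of those of $G$ \cite{Sp,LS}. So the fundamental group of the fixed point set is its braid group.
\end{proof}

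\subsection*{Example: the coset ${}^2F_4$}
Let $G=W(F_4)$, let $\phi$ be the diagram automorphism, and take $\theta=1/8$. The eigenvalue $e^{2\ii\pi/8}$ is regular for $G\phi$, and the centralizer is the group $G_8$, of degrees $8$ and $12$. Choose in $B\phi$ the involution $\boldsymbol\phi$ fixing a point above the fundamental chamber. Corollary \ref{periodic} shows that the solutions $b\in B$ of $(b\boldsymbol\phi)^8=\bpi$ form a single twisted conjugacy class. Their twisted centralizers are isomorphic to the braid group of $G_8$, which is the braid group on three strands.

\subsection{Real points}

\begin{proof}[Proof of corollary \ref{real}]
The complex conjugation of the $\BQ$-form of \cite{MM} is an antilinear involution $a\in N^\pm$, and $X(\BR)=X^a$. As $B$ is torsion-free, a homeomorphism of finite order covering $a$ is an involution. The corollary is therefore the case $Z=V$ of \ref{cyclic}.
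\end{proof}

\end{document}
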